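\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Phase portraits in polynomial time]
{Phase portraits of planar polynomial systems in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a planar polynomial vector field of degree $d$ and norm one
whose distance to the bifurcation set exceeds $\delta$. We prove that
its phase portrait on the Poincar\'e disc, including all limit cycles
and the destination and order of all separatrices, can be computed
with $(d+\log(1/\delta))^C$ bit operations, where $C$ is an absolute
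constant. We also estimate the measure of the fields that are too
close to a bifurcation for the method to apply. It follows that,
outside a set of coefficients of measure $2^{-k}$, the phase portrait
is obtained in time $(d+k)^C$. The proof constructs piecewise
algebraic curves without contact, and gives an effective answer, in
every degree, to Coppel's question of reading the phase portrait from
the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Consider a polynomial system $(\dot x,\dot y)=X(x,y)$ of degree $d$,
given by its coefficients. The basic task of the qualitative theory
is to find its phase portrait on the Poincar\'e disc. The local part
of this task is algebraic. The global part is not: one has to find
all the limit cycles, and to decide on which side of each homoclinic
or heteroclinic bifurcation the system lies.

Gasull, Giacomini and Torregrosa \cite{GGT} answered the last question,
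up to small explicit errors, for two quadratic families. They built
algebraic curves without contact near the connection. The same method
later proved Perko's conjectures for the Bogdanov-Takens system
\cite{GGPT}. In these works the uniqueness of the limit cycle is known
beforehand, the curves are found by trial, and neither success nor
cost can be predicted. We show that curves without contact determine
the whole portrait of any generic polynomial system, at polynomial
cost.

Integrating the system does not achieve this. At distance $\delta$ from
a bifurcation, an orbit may drift along a slow curve for a time like
$1/\delta$, errors may be amplified by a factor like $e^{1/\delta}$,
and a separatrix may make a power of $1/\delta$ turns before it chooses
its destination. All these quantities are at least exponential in the
number $\log(1/\delta)$ of relevant digits.

Our method has three steps. In the first one we replace orbits by
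curves whose tangent makes a very small angle with the field. Such a
curve is without contact for the slightly rotated fields. It may be far
from the true orbit, but it has the same destination.

In the second step we cut the plane along level curves of the iterated
Lie derivatives of the coordinates. Between two cuts, every orbit is
given by a single Taylor polynomial, however long it takes. This
replaces the flow by a piecewise polynomial injective map of a union of
intervals, with polynomially many pieces.

In the third step we iterate this map, using planarity and repeated
squaring to skip the long spirals, and we read the portrait from the
winding numbers of the curves obtained.

Coppel \cite{C} hoped that the portraits of quadratic systems could be
characterized by algebraic inequalities on the coefficients. This is
impossible in exact form \cite{DF}, and the proposal of \cite{GGT} was
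to do it outside a thin neighbourhood of the bifurcation set. Our
results carry out this proposal in the space of all systems of a given
degree.

Let $\mathcal X_d$, $d\ge2$, be the space of real polynomial fields of
degree at most $d$, with the Euclidean norm of the coefficients. The
\emph{bifurcation set} $\Sigma\subset\mathcal X_d$ consists of the
fields whose Poincar\'e compactification has a non-hyperbolic singular
point, a non-hyperbolic periodic orbit, or a saddle connection not
contained in the equator. Let $\Delta\subset\Sigma$ be the set of fields
that have a real zero with $\det DX=0$, or whose homogeneous part
$X^{(d)}$ of degree $d$ vanishes at a nonzero real vector. We identify
$\R^2$ with $\mathbb C$ and write $X_\alpha=e^{i\alpha}X$. For
$\delta=2^{-L}$, with $L\ge4$ an integer, we say that $X$ is
\emph{$\delta$-stable} if
\[
\|X\|\le1,\qquad \dist(X,\Delta)\ge\delta,\qquad
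X_\alpha\notin\Sigma\quad\text{for }|\alpha|\le\delta .
\]
This holds in particular if $\|X\|\le1$ and $\dist(X,\Sigma)>\delta$.

\begin{theorem}\label{main1}
There are an absolute constant $C$ and a deterministic algorithm with
the following property. Given $d$, $L$ and the first $(d+L)^C$ binary
digits of the coefficients of a $2^{-L}$-stable field
$X\in\mathcal X_d$, it finds the phase portrait of $X$ on the Poincar\'e
disc, up to topological equivalence, in a number of bit operations
polynomial in $d+L$.
\end{theorem}

\begin{theorem}\label{main2}
There is an absolute constant $C$ such that, for all $d,k\ge2$ and
$\delta=2^{-(d+k)^C}$, the fields that are not $\delta$-stable have
normalized measure at most $2^{-k}$ in the unit sphere of
$\mathcal X_d$.
\end{theorem}

\begin{corollary}
Outside a set of measure $2^{-k}$ in the unit sphere of $\mathcal X_d$,
the phase portrait is computed from the coefficients in time polynomial
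in $d+k$.
\end{corollary}

The output is the list of data in Theorem~\ref{known}.(ii) below. The
closest earlier result that we know is due to Gra\c ca and Zhong
\cite{GZ}. They proved that the periodic orbits of a structurally stable
field on a disc are computable, by a grid refinement that comes with no
polynomial bound. They also proved that the number of periodic orbits is
not computable for arbitrary polynomial fields, so some stability
hypothesis is needed. We know of no earlier polynomial bound for
computing the portrait, even for $d=2$. In Subsection~\ref{relation} we
discuss other related work and the ideas that we borrow, and in
Subsection~\ref{final} we use Theorem~\ref{main1} to locate
bifurcations.

\section{Rotated fields and curves without contact}\label{s2}

We rely on the following classical facts, see \cite{So} for (i) and
\cite{Pe,OS} for (ii).

\begin{theorem}\label{known}
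\begin{enumerate}[(i)]
\item The set $\Sigma$ is closed. If $X\notin\Sigma$, then $X$ has
finitely many periodic orbits, and every limit set in the disc is a
singular point or a periodic orbit. Along a path in
$\mathcal X_d\setminus\Sigma$ the portrait changes by an isotopy.
\item The portrait of $X\notin\Sigma$ is determined by the following
data: the types of the singular points, and the cyclic order of those on
the equator; the stability and orientation of each periodic orbit, and
the singular points and cycles inside it; the limit sets of each
separatrix; and the order of the separatrices at each singular point and
on each side of each periodic orbit.
\end{enumerate}
\end{theorem}

Throughout the paper, \emph{few} means at most $(d+L)^C$ with $C$
absolute. A positive number is \emph{moderate} if the absolute value of
its logarithm is bounded in this way, and \emph{computable} means
computable with few bit operations. The letter $\Lambda$ denotes a
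moderate upper bound that may grow from line to line. It depends only on
the parameters already chosen. We make a bounded number of successive
choices, so all bounds remain polynomial.

A semialgebraic set, function or point has \emph{low complexity} if it is
defined by a first order formula with a bounded number of real variables
and few integer polynomials, whose degrees and bit sizes are also at most
$(d+L)^C$. Quantifier elimination and cylindrical decomposition are
computable for such formulas, and a positive number of low complexity is
moderate \cite[Chap.~11]{BPR}.

A \emph{$\lambda$-curve} of a field is a regular piecewise $C^1$ curve
that avoids its zeros and whose tangent makes an angle at most $\lambda$
with the field. We always have $\lambda\le1/10$. A $\lambda$-curve of
$X_\alpha$ is without contact for $X_\beta$ when
$\dist(\alpha-\beta,\pi\Z)>\lambda$. A closed $\lambda$-curve contains a
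simple closed one, which surrounds a zero. Moreover,
\begin{equation}\label{disj}
\parbox{0.82\textwidth}{a closed $\lambda$-curve of $X_\alpha$ and a
closed $\lambda'$-curve of $X_\beta$ are disjoint if
$\dist(\alpha-\beta,\pi\Z)>\lambda+\lambda'$,}
\end{equation}
because all their intersections would have the same sign.

\subsection{The ends}\label{ends}

Assume that $\|X\|\le1$ and $\dist(X,\Delta)\ge2^{-L}$. Then
$|X^{(d)}|\ge2^{-L-d}$ on the unit circle, since otherwise a change in
the coefficient of $x^d$ or $y^d$ would put $X$ in $\Delta$. So the zeros
of $X$ lie in a disc of moderate radius. At each point of such a disc,
either $|X|$ or the least singular value of $DX$ is at least $1/\Lambda$,
since otherwise a small affine perturbation would put $X$ in $\Delta$.
Hence the zeros, which are at most $d^2$, are moderately separated. They
are computable to any moderate precision, and $|X|$ has a moderate lower
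bound at moderate distance from them.

We call the zeros and $\infty$ the \emph{punctures}. Near a puncture $s$
we use the conformal coordinate $\zeta=u+i\varphi$ given by
\[
z=s+R^{-1}e^{-\zeta},\qquad\text{or}\qquad z=Re^{\zeta}\ \text{ if }
s=\infty .
\]
The half-cylinder $u\ge0$ is the \emph{end} of $s$, and $u$ is the
\emph{height}. Points outside the ends are considered lower than all
points in them. In this coordinate the argument of $X_\alpha$ is
\[
\psi_s(\varphi)+\alpha+O(\Lambda_0e^{-u}/R),
\]
where $\psi_s$ comes from $DX(s)$ or from $X^{(d)}$. The function $\psi_s$
is $\Lambda_0$-Lipschitz, with $\Lambda_0\ge1$ moderate and independent of
$R$. Given a moderate $\kappa\le10^{-3}$, we fix moderate integers $R$ and
$U$ that are large compared with $\Lambda/\kappa$. A curve \emph{climbs}
an end if it has a subarc in this end going from height $0$ to height $U$.

\begin{lemma}\label{climb}
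Suppose that a $\lambda$-curve of $X_\alpha$ climbs an end. The climbing
subarc contains a point $p$, of height at most $U-1$, with two properties.
For every large $h>0$, a $(\lambda+\kappa)$-curve in the end joins $p$ to
$p+h$. Some $(\lambda+\kappa)$-curve goes from $p$ to the puncture, passing
through points $p+h$ with $h$ arbitrarily large.
\end{lemma}

\begin{proof}
Consider the first points of the subarc at heights $1,\dots,U$. Two of
them, $p$ and a later one $p'$, have values of $\varphi$ within $2\pi/U$.
The arc between them has length at least $1$. Add to $\varphi$ a correction
linear in arclength, so that the arc ends exactly above $p$. Its angle with
the field changes by $O(\Lambda_0/U+\Lambda_0/R)$, and the same holds for
its upward translates. Concatenating the translates gives the second curve.
To obtain the first one, take finitely many translates and contract the
heights towards that of $p$ by a factor close to $1$.
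\end{proof}

The separatrices of a finite saddle, and the singular points at infinity,
correspond to directions $\varphi$ with $\psi_s(\varphi)+\alpha\in\pi\Z$.
We have $\psi_s'>0$ at the direction of a separatrix, finite or at infinity,
and $\psi_\infty'<0$ at a node. It follows that
\begin{equation}\label{left}
\parbox{0.82\textwidth}{as $\alpha$ increases, the direction of an unstable
separatrix moves to its left, and that of a stable one moves to its right.}
\end{equation}

\subsection{Limit cycles and separatrices}

In this subsection $X$ is $\delta$-stable and $\kappa=\delta/100$. Each of
the above directions continues to a strictly monotone function
$\varphi(\alpha)$, $|\alpha|\le\delta$. Its \emph{strip} is the part of the
end between $\varphi(-\delta/2)$ and $\varphi(\delta/2)$. The strips are
disjoint, and $X$ is almost vertical in them. A $\delta/3$-curve cannot
leave through the sides of the strip of an unstable separatrix, nor through
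those of the strip of a stable node at infinity.

Each limit cycle $\gamma\subset\R^2$ of $X$ continues to cycles
$\gamma_\alpha$ of $X_\alpha$, $|\alpha|\le\delta$, and these fields have no
other cycles. By the theory of rotated fields \cite{Duff}, the
$\gamma_\alpha$ foliate an annulus $A_\gamma$, and different annuli are
disjoint. Let $A_\gamma[a,b]$ be the union of the $\gamma_\alpha$ with
$a\le\alpha\le b$. If $\gamma$ is stable, then $A_\gamma$ lies in the basin
of each $\gamma_\alpha$, and $X_\alpha$ crosses every other leaf towards
$\gamma_\alpha$. Thus a $\lambda$-curve of $X_\alpha$ cannot leave
$A_\gamma[a,b]$ if $a<\alpha-\lambda$ and $b>\alpha+\lambda$. For unstable
cycles the same holds in reverse time.

\begin{lemma}\label{cycles}
\begin{enumerate}[(i)]
\item Let $|\alpha|\le\delta/2$. Every closed $\kappa$-curve of $X_\alpha$
lies in some $A_\gamma[\alpha-2\kappa,\alpha+2\kappa]$, and turns around it
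at least once in the direction of $\gamma$.
\item The annuli $A_\gamma[-0.9\delta,0.9\delta]$ lie below height $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{disj}, the curve either lies in one of these annuli or misses
all of them. Assume the latter, and take a simple closed subcurve $c$. As
$\beta$ goes from $\alpha-2\kappa$ to $\alpha+2\kappa$, no singular point or
cycle of $X_\beta$ meets $c$. For one extreme value of $\beta$ the field
crosses $c$ inwards, so some orbit has its $\alpha$-limit outside $c$ and its
$\omega$-limit inside. By Theorem~\ref{known}.(i), such an orbit also exists
for the other extreme value. There the field crosses $c$ outwards, which is
a contradiction. For the last assertion, project $A_\gamma$ onto $\gamma$
along the orthogonal trajectories of the leaves. The projection of the curve
is strictly monotone.

(ii) Let $|\beta|\le0.9\delta$ and, reversing time if necessary, let $\gamma$
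be stable. If $\gamma_\beta$ were contained in an end, its upward translates
would be closed $\kappa$-curves of $X_\beta$. By \eqref{disj} they would all
remain in the compact set $A_\gamma$, which is absurd. So if $\gamma_\beta$
reaches height $U$, it climbs an end. Lemma~\ref{climb} then gives a
$\kappa$-curve of $X_\beta$ that leaves $A_\gamma$, which is impossible.
\end{proof}

Let $W\subset\R^2$ be an unstable separatrix of a saddle of $X$, finite or at
infinity. Let $W_\alpha$ be its continuation, and put
$H(\alpha,t)=W_\alpha(t)$, with $t\in\R$ a smooth parameter along the orbits.

\begin{lemma}\label{sep}
Let $0\le\lambda<\mu\le\delta/3$, and let $c$ be a $\lambda$-curve of $X$ that
starts on some $W_\alpha$ with $|\alpha|\le\mu$.
\begin{enumerate}[(i)]
\item The curve $c$ lifts through $H$ to $[-\mu,\mu]\times\R$. If $\omega(W)$
is a limit cycle $\gamma\subset\R^2$, this holds until $c$ enters
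$A_\gamma[-\delta/2,\delta/2]$, where it stays. If $c$ meets an annulus
$A_{\gamma'}$, then $\omega(W)=\gamma'$.
\item Suppose that $\lambda\le\delta/4$ and that $c$ climbs the end of $s$.
If $s$ is finite, then $\omega(W)=s$. If $s=\infty$, then $\omega(W)$ is the
equator or a node at infinity, and in the last case $c$ enters the strip of
this node during the climb and stays there.
\item In the situation of (ii), an orbit of $X_\beta$, $|\beta|\le\delta/4$,
that starts at height at least $U$ in this end (in this strip, in the case of
a node at infinity) stays in it and tends to $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $m=\det(X_\alpha,\partial_\alpha H)$ is positive near the
saddle, by \eqref{left} and the smooth dependence of unstable manifolds on
parameters. Along the orbit it satisfies
$\dot m=(\operatorname{div}X_\alpha)m+|X|^2$, so it stays positive. Hence $H$
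is a local diffeomorphism, and $\alpha$ increases to the left of the orbits.
Since $\lambda<\mu$, the lift of $c$ points inwards along $\alpha=\pm\mu$. It
cannot tend to $t=-\infty$, because $c$ descends in the strip of $W$. As
$t\to+\infty$, the point $H(\alpha,t)$ approaches $\omega(W_\alpha)$ uniformly
in $\alpha$. So the lift can cease to exist only inside the stated annulus.
Finally, $W_\alpha$ meets $A_{\gamma'}$ only if it tends to $\gamma'_\alpha$.

(ii) Continue $c$ from the point $p$ of Lemma~\ref{climb} to the puncture, and
apply (i) with $\mu=\delta/3$. The new curve is not trapped in an annulus, so
$t\to+\infty$ along its lift. This identifies $\omega(W)$. If $\omega(W)$ is a
node at infinity, the points $p+h$ lie in its strip for some large $h$, and
hence so does $p$.

(iii) For a node at infinity this is clear. At a finite sink, $\det DX$ is
moderate. The trace $2\operatorname{Re}(e^{i\beta}\partial_zX)$ does not vanish
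for $|\beta|\le\delta$, and $|\partial_zX|^2\ge\det DX$. So the trace has
moderate modulus for $|\beta|\le\delta/4$. Thus there is a quadratic Lyapunov
function of moderate eccentricity on the end, and the height drops by at most
$\log\Lambda<U$. If the equator is periodic, then $\varphi$ is monotone along
the orbits in the end, with $|du/d\varphi|\le2/\delta$. So the return map is
defined for $u\ge U$. It has no fixed point there by Lemma~\ref{cycles}.(ii),
and it increases $u$ because the equator attracts.
\end{proof}

\section{A one-dimensional model of the flow}\label{s3}

Height $U$ corresponds to a radius that is not moderate, so we first compress
the ends. Write $u=\log q+(q-1)^4$ with $q\ge1$, and put
\[
w=s+(Rq)^{-1}e^{-i\varphi},\qquad\text{or}\qquad w=Rq\,e^{i\varphi}\
\text{ if }s=\infty .
\]
Outside the ends put $w=z$. This is a $C^3$ change of variables. Let $\Omega$
be the compact region obtained by cutting each end along a circle, with
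rational centre and radius, very close to $q=U$. It contains all points of
height at most $U+1$. On the region $q\le2U$, angles are distorted by at most a
moderate factor, and the unit field $\xi=\xi_\alpha$ that corresponds to
$X_\alpha$ has moderate $C^2$ norm. In this section $\lambda$-curves refer to
$\xi$.

Fix a moderate $\e$, so small that $3\e$-curves of $\xi$ are $\kappa$-curves of
$X_\alpha$. We can compute a piecewise polynomial field $Y$ of low complexity
on $\Omega$, with $\Lambda^{-1}\le|Y|\le\Lambda$, whose angle with $\xi$ is at
most $\e/10$. Outside the ends it suffices to round the coefficients. In an end,
$\xi$ is positively proportional to a vector of moderate length that is
polynomial in $e^{\pm i\varphi}$, $q^{\pm1}$ and $e^{-(q-1)^4}$. The radius and
its inverse are replaced by Taylor polynomials in the squared radius, on few
dyadic annuli. The exponential is replaced by a Taylor polynomial, or by $0$
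where it is negligible.

\subsection{A first approach: one Taylor step}

\begin{lemma}\label{taylor}
Let $T\ge1$, $0<\theta\le T^{-r}$, $t\le T$ and $f\in C^r[0,t]$. Suppose that
each $|f^{(k)}|$, $0\le k\le r$, either is constant or omits on $(0,t)$ all the
values $\theta,2\theta,4\theta,\dots$ Then the numbers $M_k=\max|f^{(k)}|$
satisfy $t^kM_k\le\max(M_0,4)$.
\end{lemma}

\begin{proof}
If $M_k\le\theta$, then $t^kM_k\le1$. Otherwise $|f^{(k)}|\ge M_k/2$ everywhere,
so $tM_k/2$ is at most the oscillation of $f^{(k-1)}$. This oscillation is at
most $M_{k-1}/2$ if $M_{k-1}>\theta$, and at most $2\theta$ otherwise. Hence
$t^kM_k\le\max(t^{k-1}M_{k-1},4)$.
\end{proof}

\begin{lemma}\label{approx}
Let $f$ be a function of low complexity on an interval, with graph in a disc of
moderate radius. Let $\rho,\tau$ be moderate and let $n\le(d+L)^C$. After
deleting few intervals of length at most $\rho$, one can cut the domain into few
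closed rational intervals $I$, on which $f$ is continuous, and compute
polynomials $P$ with $|f-P|\le\tau$ on $I$. Moreover, either $P$ is constant, or
$|P'(z)/P'(z')-1|\le1/n$ for all complex $z,z'$ within $10|I|$ of $I$.
\end{lemma}

\begin{proof}
Delete neighbourhoods of the end points and of the points where $f$ is not
analytic. By implicit differentiation, few derivatives of $f$ have low
complexity, so they have moderate bounds on what remains. Cut at the points
where they take the values of Lemma~\ref{taylor}, deleting small neighbourhoods
to get rational ends. On each piece the Taylor polynomial of degree $r-1$ has
error at most $\max(M_0,4)/r!$. Choose $r$ so that this is less than $\tau/2$,
and round the coefficients. Finally delete neighbourhoods of the real parts of
the zeros of $P'$, and subdivide dyadically until $100n|I|\deg P$ is less than
the distance from $I$ to these zeros. This produces few intervals.
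\end{proof}

We now choose moderate numbers $\ell\ll\e/\Lambda$ and $\rho\ll\e\ell$, and a
moderate $T\ge 4\Lambda\operatorname{diam}\Omega$. After them we choose $r$, so
that $h=2^{-r/2}$ is moderate and small enough. Let $\theta\le T^{-r}$ be a
moderate power of $2$. Let $\Gamma$ be the union of $\partial\Omega$, the
boundaries of the pieces of $Y$, and the curves
\[
|Y^kx|=2^j\theta,\qquad |Y^ky|=2^j\theta,\qquad 1\le k\le r+1,\quad j\ge0,
\]
in each piece. Here $w=x+iy$, the field $Y$ acts as a derivation, and constant
polynomials are omitted. Only few of these curves meet $\Omega$. We may add to
$\Gamma$ a prescribed set $V$ of few points of low complexity.

Decompose $\Gamma$ into few vertices, which include $V$, and few disjoint open
analytic edges. We arrange that each edge is a graph of slope at most $1$ over
one of the axes, which parametrizes it, and that it is of one of two kinds. On a
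\emph{section}, the angle with $Y$ exceeds $\e$ for every adjacent piece. On a
\emph{rail}, it is at most $\e$ for some adjacent piece. Thus $\e/2$-curves cross
each section transversally in a fixed direction, and a suitably oriented rail is
a $2\e$-curve. Let $F$ be the union of the vertices and the rails.

For an interior point $p$ of $\Omega$ not in $F$, let $y_p(t)$ be the orbit
through $p$ of the polynomial that defines $Y$ on the piece which this orbit
enters. Let $t_1>0$ be the first time at which it meets $\Gamma$, and put
$\Pi(p)=y_p(t_1)$. Let $c_p$ be the Taylor polynomial of degree $r$ of $y_p$ at
$t=0$. We follow $c_p$ until it meets $\Gamma$ again or comes within $\rho$ of
$F$. If it meets $\Gamma$ first, we say that $p$ is \emph{clear} and call
$\Psi(p)$ the point reached. The map $\Psi$ has low complexity.

\begin{lemma}\label{hit}
The arc of $c_p$ just described is an $\e/4$-curve. If $p$ is clear, then
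$\Psi(p)$ and $\Pi(p)$ lie on the same section, at distance less than $\rho/10$.
\end{lemma}

\begin{proof}
In this proof $\Lambda$ does not depend on $r$. On $[0,t_1]$ one component of $Y$
keeps its sign and has modulus at least $|Y(p)|/4$, so $t_1\le T$. By
Lemma~\ref{taylor}, $|y_p^{(k+1)}|\le\Lambda t_1^{-k}$ on $[0,t_1]$ for $k\le r$.
We claim that
\begin{equation}\label{close}
|c_p-y_p|\le\Lambda h^2,\qquad |c_p'-y_p'|\le\Lambda h\qquad\text{on }[0,t_1+h].
\end{equation}
Choose a moderate $t_0$, independent of $r$, such that all the orbits are
holomorphic, with velocity at most $\Lambda$, for $|t|\le4t_0$. If $t_1\le t_0$,
then \eqref{close} follows from Cauchy's estimates. If $t_1>t_0$, both errors are
at most $\Lambda/r!$ on $[0,t_1]$, and the bounds on the derivatives give
$|c_p''|\le\Lambda e^2/t_0$ on $[0,2t_1]$. This again implies \eqref{close}.

Let $t_*$ be the smaller of $t_1+h$ and the first time at which $y_p$ comes within
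$\rho/2$ of $F$. On $[0,t_*]$ the curves $(1-\nu)y_p+\nu c_p$, $0\le\nu\le1$, are
$\e/4$-curves that avoid $F$. So they meet $\Gamma$ only by crossing sections
transversally. As $\nu$ varies, the positive crossing times move by at most
$\Lambda h^2/\e<h/2$. They collide neither with each other nor with $0$, because
the sections are disjoint.

If $t_*=t_1+h$, the first crossing of $c_p$ is therefore the continuation of $t_1$.
Otherwise $c_p$ is within $\rho$ of $F$ at time $\max(0,t_*-h)$. If $p$ is clear,
its first crossing occurs before this time, and again it is the continuation of
the first crossing of $y_p$. In both cases the arc ends by time $t_*$, and for
clear $p$ we get $|\Psi(p)-\Pi(p)|\le\Lambda h$.
\end{proof}

\subsection{Construction of the model}

Let $K$ be the number of sections.

\begin{proposition}\label{model}
One can compute few points, called stations, few polynomial maps
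$P_j\colon I_j\to J_j$ between closed intervals of sections, called branches, and a
moderate $\tau$, with the following properties.
\begin{enumerate}[(a)]
\item From any point of $\Omega$ a $3\e$-curve leads to a station, to
$\partial\Omega$ or to some $I_j$. From a point of a section that is outside all the
$I_j$, or within $\tau$ of an end of one of them, such a curve leads to a station or
to $\partial\Omega$. The curves that end at stations have positive length.
\item If $x\in I_j$ and $|x'-P_j(x)|\le\tau$, a $3\e$-curve joins $x$ to $x'$. It
avoids $V$ and depends continuously on $(x,x')$.
\item The $I_j$ are pairwise disjoint, and so are the $J_j$. Within complex distance
$10|I_j|$ of $I_j$ we have $|P_j'(z)/P_j'(z')-1|\le1/(10K)$.
\item Let $P$ be the injective partial map formed by the branches. The successive
visits of an orbit of $P$ to any section form a monotone sequence.
\end{enumerate}
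The curves in (a) and (b) are computable when the given points have low complexity.
\end{proposition}

\begin{proof}
On the sections not contained in $\partial\Omega$, the time that $c_p$ takes to reach
$\Psi(p)$ has a positive lower bound, by transversality and compactness away from $F$.
Its infimum has low complexity, so it is moderate. Hence there is a moderate
$\tau\ll\rho$ such that the end point of any of these arcs can be moved by $4\tau$,
adding a term linear in $t$, and the result is an $\e/2$-curve that avoids $F$.

Split these sections, up to few points, into few intervals on which either no point is
clear, or $\Psi$ takes values in one section. In the second case, unless the target is
in $\partial\Omega$, apply Lemma~\ref{approx} to $\Psi$ with $n=10K$. Let $\hat I$ be
one of the resulting intervals and $P_j$ its polynomial. If $|P_j(\hat I)|\ge3\rho$,
choose a rational interval $I_j\subset\hat I$ whose image $J_j$ is $P_j(\hat I)$ with a
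piece of length between $\rho/2$ and $\rho$ removed at each end. These are the branches,
and (b) holds.

The map $\Pi$ is injective on the clear points of the sections, by uniqueness of
solutions, and it is continuous on $\hat I$. By Lemma~\ref{hit},
$|P_j-\Pi|<\rho/4$ on $\hat I$. So $J_j\subset\Pi(\operatorname{int}\hat I)$, which
proves (c). Also $\Pi^{-1}\circ P_j$ is increasing. Therefore, inside the flow box of
$Y$ over $\operatorname{int}\hat I$, we can join the points $x\in I_j$ to the points
$P_j(x)$ by pairwise disjoint arcs. These flow boxes are disjoint off $\Gamma$. So each
orbit of $P$ is traced by a simple, possibly closed, curve that crosses each section in
a fixed direction. The Jordan curve argument of the Poincar\'e-Bendixson theorem
gives (d).

Mark the vertices, the splitting points, one point of each deleted interval, and the
images under $\Psi$ of the ends of each $\hat I$. To a marked point $v$ attach the
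station $v^*=v+\ell\,Y(v)/|Y(v)|$. The segment from any point within $10\rho$ of $v$ to
$v^*$ is an $\e$-curve. A point within $\rho$ of a rail can follow a translate of this
rail, which is a $3\e$-curve, until it is within $\rho$ of a vertex. By Lemma~\ref{hit},
every point thus leads to a station or to a section. We stop any curve that reaches
$\partial\Omega$. If $x\in\hat I$ is outside the branch interval, then $\Psi(x)$ is within
$10\rho$ of a marked point. After decreasing $\tau$, the same holds within $\tau$ of the
ends of $I_j$. This proves (a).
\end{proof}

\subsection{Long orbits}

A \emph{loop map} is a composition $g$ of branches that passes through distinct sections
and returns to the first one. It has at most $K$ factors, and its domain is an interval
$D$. By (c) and induction on the number of factors,
\[
|g'(z)/g'(z')-1|\le(1+1/(10K))^K-1<1/8
\]
on the disc of radius $4|D|$ about the midpoint of $D$. Indeed, as long as this bound
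holds for a partial composition, it sends the disc into the neighbourhood where (c)
applies to the next factor. Hence, when $|D|$ is moderate, we can compute a polynomial
$e$ of few terms with
\begin{equation}\label{e}
|g(z)-z-e(z)|\le\tau/100
\end{equation}
on the concentric disc of radius $2|D|$.

A \emph{run} is a curve that follows an orbit of $P$ by means of (b), except that its
last point may be displaced by $\tau$. A \emph{coded curve} is a concatenation of few
computed arcs and few runs. Each run is given by its end points, of low complexity, and
by its sequence of branches, written as a product of few powers of words of length at
most $K$, with moderate exponents in binary.

\begin{lemma}\label{long}
\begin{enumerate}[(i)]
\item From any point of $\Omega$ of low complexity one can compute a coded $3\e$-curve
that either reaches $\partial\Omega$ or ends with a closed coded curve.
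\item One can compute few closed coded $3\e$-curves with the following property. If a
nonempty compact set $A\subset\operatorname{int}\Omega$ cannot be left by any
$3\e$-curve, then $A$ contains one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We alternate the moves of (a) with runs. If a station occurs twice, we have a closed
curve. So it suffices to compute one run. We follow an exact orbit of $P$ with high
precision. We stop and use (a) when a computed point is outside the $I_j$ or within
$\tau$ of one of their ends. We also stop when we find a loop map $g$ with
$|g(x)-x|\le0.9\tau$ at the current point $x$, because then (b) gives a closed curve.

By (d), an orbit that has changed branch on a section never returns to the former branch.
So it splits into few blocks, in each of which only one branch per section is used. After
at most $K$ steps, a block consists of iterations of one loop map $g$. If two turns are
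made without stopping, its domain $D$ has moderate length. It remains to skip the
iterations of $g$ for which $x\in D$ and $|e(x)|\ge\tau/2$.

This set is at moderate distance from the zeros of $e$. As in Lemma~\ref{approx}, we cover
it by few intervals $E$, with $|E|\le|D|/10$, such that within distance $10|E|$ of $E$ the
function $|g(z)-z|$ lies between $a/2$ and $2a$ for some $a\ge\tau/4$. The orbit is
monotone, so it crosses each $E$ once. If $a\ge|E|/10$, this takes a bounded number of
steps.

Otherwise consider the powers $g^{2^i}$ with $2^ia\le|E|/4$. They are holomorphic on the
disc of radius $8|E|$ about the midpoint of $E$, where they move points by at most
$2^{i+1}a\le|E|/2$. So their derivatives are bounded by an absolute constant on the disc of
radius $6|E|$. We approximate them by polynomials $G_i$ of degree $m$, where $G_{i+1}$ is
the rounded truncation of $G_i\circ G_i$. We measure the error $\eta_i$ on a disc whose
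radius starts at $4|E|$ and decreases by $3\cdot2^ia$ at step $i$, and so stays above
$2|E|$. Truncation multiplies the supremum norm on a disc by at most $m+1$. Hence
\[
\eta_{i+1}\le C(m+1)\eta_i+C2^{-m}|E| .
\]
There are few values of $i$, so any moderate precision is reached with a polynomially
bounded $m$. A bounded number of applications of the largest power, followed by a binary
search with the smaller ones, carries the orbit across $E$. We make the last turns before
the end of $D$ by single steps.

The whole computation composes few maps, and their Lipschitz constants are moderate and
independent of the working precision. So a moderate working precision suffices.

(ii) For $k\le K$, the domains of the compositions of $k$ branches are disjoint intervals.
Each of their ends is sent to an end of some $I_j$ by an iterate of $P$ of order less than
$k$. Since $P$ is injective, there are few such domains. Choose a moderate $\tau_1$ so that
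any point of a domain within $3\tau_1$ of its ends has an iterate at distance less than
$\tau$ from an end of some $I_j$. Extending words one letter at a time, and discarding
domains shorter than about $\tau_1$, we compute all loop maps with $|D|\ge2\tau_1$. For each
of them let $D'$ be a rational interval obtained by shortening $D$ by about $\tau_1$ at both
ends. Choose a point in each component of $\{x\in D':|e(x)|\le\tau/2\}$. By \eqref{e} and
(b), it lies on a closed curve. Our list consists of these curves and of the closed curves
obtained by (i) from all the stations in $\Omega$.

If $A$ contains a station, we are done. Otherwise, by (a), it contains an infinite orbit of
$P$ that stays at distance at least $\tau$ from the ends of the $I_j$. By (d), its visits to
some section converge to a fixed point $x\in A\cap D'$ of a loop map $g$. On the component of
$x$ we have $|g-\mathrm{id}|\le0.6\tau$. So (b) allows us to move along this component, in
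either direction, by up to $0.4\tau$ per turn. Hence $A$ contains the chosen point and its
closed curve.
\end{proof}

\begin{remark}\label{integrals}
Consider a set of few points, each in $V$ or at the centre of a hole of $\Omega$, and a coded
curve that avoids them. By the continuity in (b), in the complement of these points the curve
is homotopic to a computable product of few polygonal paths and powers of polygonal loops.
Hence we can compute, to any moderate precision, the variation of $\log(w-a)$ along the curve,
and the integrals of $\log(w-a)\,dw/(w-b)$, for $a,b$ in this set. Indeed, a loop repeated $n$
times contributes a polynomial in $n$ of degree at most two.
\end{remark}

\section{The phase portrait}

The curves that replace different separatrices may cross each other. The next lemma recovers
the order of the true separatrices in spite of this. Let $c_1,c_2,c_3$ be paths in the Riemann
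sphere from distinct points $a_1,a_2,a_3\in\mathbb C$ to a common point $b$, such that $c_i$
avoids $a_j$ for $j\ne i$. With indices modulo $3$, put
\[
\Theta=\sum_{i=1}^3\operatorname{Im}\int_{c_i}d\log\frac{w-a_{i+1}}{w-a_{i+2}} .
\]

\begin{lemma}\label{order}
The number $\Theta$ does not change under continuous deformations of such configurations. If
the paths are simple and meet only at $b$, then $\Theta=\pm\pi$, and the sign gives their cyclic
order at $b$.
\end{lemma}

\begin{proof}
The product of the three quotients is $1$ at $b$, and the product of their initial values is $-1$.
So $\Theta\in\pi+2\pi\Z$, which proves the first claim. For the second one, use a M\"obius map and
an isotopy to assume that $b=\infty$ and that the paths are radial outside a disc. Let
$\vartheta_{ij}\in(0,2\pi)$ be the counterclockwise angle from the ray of $c_i$ to that of $c_j$.
Let $v_{ij}$ be the variation of $\arg(w-a_j)$ along $c_i$.

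Cut the paths at a very large circle. Since they are disjoint, $\arg(c_i(t)-c_j(t'))$ has a
continuous determination on the square of parameters. Moving first $t$ and then $t'$, it changes
by $v_{ij}+(\vartheta_{ij}-\pi)/2$, in the limit of large radius. In the other order it changes by
$v_{ji}+(\pi-\vartheta_{ij})/2$. Hence $v_{ij}-v_{ji}=\pi-\vartheta_{ij}$, and
\[
\Theta=3\pi-(\vartheta_{12}+\vartheta_{23}+\vartheta_{31}).
\]
The sum in parentheses is $2\pi$ or $4\pi$, according to the cyclic order.
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}

Take $\kappa=\delta/100$. We compute in turn the data of Theorem~\ref{known}.(ii). We use the models
of Section~\ref{s3} for the six fields $\pm X_\alpha$, $\alpha\in\{0,\pm\delta/2\}$. Their
construction needs only few digits of $X$.

\emph{Singular points.} The finite zeros are computable to any moderate precision. The determinant,
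and the trace when the determinant is positive, have moderate modulus, as in Lemma~\ref{sep}.(iii).
This gives their types. If $s$ is a saddle or $\infty$, then $\psi_s$ is strictly monotone on each
component of $\{\dist(\psi_s,\pi\Z)\le\delta\}$, by $\delta$-stability. So an approximation of $\psi_s$
within $\kappa/10$ gives the separatrix directions and the singular points at infinity, with their types
and their order. It also gives disjoint arcs of directions containing their strips.

\emph{Curves that replace the separatrices.} For each unstable separatrix $W$, choose a point
$a_W\in\partial\Omega$ of low complexity in its strip, at which $\psi_s$ is within $\kappa/2$ of $\pi\Z$.
The descending vertical ray through $a_W$ is a $\kappa$-curve of $X$. At great heights it lies between
$W_{-2\kappa}$ and $W_{2\kappa}$, so Lemma~\ref{sep} applies to it with $\mu=2\kappa$. From $a_W$ follow a
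close rational approximation of this ray until it leaves the end. Continue with Lemma~\ref{long}.(i), using
a model of $X$ in which $V$ contains all the points $a_W$. We obtain a coded $\kappa$-curve $c_W$.

If $c_W$ ends on $\partial\Omega$, it has climbed an end, and Lemma~\ref{sep}.(ii) identifies $\omega(W)$.
Otherwise it ends at a point $q_W$ of a closed $\kappa$-curve. By Lemmas~\ref{cycles}.(i) and \ref{sep}.(i),
$q_W\in A_\gamma[-2\kappa,2\kappa]$ with $\gamma=\omega(W)$. Stable separatrices are treated with $-X$.

\emph{Limit cycles.} Apply Lemma~\ref{long}.(ii) to $X_\alpha$ and $-X_\alpha$. By Lemma~\ref{cycles}, each
curve obtained lies in some $A_\gamma[\alpha-2\kappa,\alpha+2\kappa]$. Each of these annuli lies in the
interior of $\Omega$ and traps the $\kappa$-curves of one of the two fields, so it contains one of the curves.

We do this first for $\alpha=0$. Let $\mathcal Q$ consist of one point of each curve and of the points $q_W$.
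Then we do it for $\alpha=\pm\delta/2$, with $\mathcal Q$ and the points $a_W$ included in $V$. We obtain a
family $\mathcal C$ of closed curves without contact for $X$. Every cycle $\gamma$ has one of them in $A_\gamma$
on each of its sides.

By Remark~\ref{integrals} we know, for each curve of $\mathcal C$, which zeros and which points of $\mathcal Q$
it surrounds, that is, those around which its winding number is not zero. Two points of $\mathcal Q$ belong to
the same annulus if and only if no curve of $\mathcal C$ separates them. This gives the list of limit cycles,
and completes the list of limit sets of the separatrices. The smallest surrounded set that contains the points
of $\gamma$ tells us which zeros and cycles lie inside $\gamma$. The orientation of $\gamma$ is the sign of the
winding number, around a zero inside it, of one of its closed $\kappa$-curves for $X$.

Stability is now found from the inside outwards. Consider the region between $\gamma$ and the cycles immediately
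inside it. If it contains a saddle, some separatrix tends to $\gamma$, forwards or backwards, and this decides the
stability. Otherwise the region is an annulus between $\gamma$ and a single cycle or zero, of the opposite stability.
The same applies to the equator if it is periodic, and its orientation is given by $\psi_\infty$.

\emph{Order of the separatrices.} Let $W_1,W_2,W_3$ be unstable separatrices that tend to the same sink, or to the
same periodic orbit from the same side. Write $c_i$, $a_i$ and $q_i$ for the corresponding curves and points. We
complete the $c_i$ to paths with a common end $b$.

If the limit is a finite sink or the equator, let $b$ be the puncture and add vertical rays. By
Lemma~\ref{sep}.(iii), each ray can be deformed inside the end to the rest of the orbit $(W_i)_\alpha$ on which the
lift of $c_i$ ends. Then we deform the lift to $\alpha=0$, keeping its initial point on $\partial\Omega$. All the
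intermediate paths lie on orbits $(W_i)_\alpha$ with $|\alpha|\le2\kappa$. By Lemma~\ref{sep}.(ii), these orbits do
not meet $\partial\Omega$ in the strip of any other unstable separatrix. So the deformation is allowed in
Lemma~\ref{order}. It ends at the true separatrices, which are disjoint. Hence $\Theta$, which is computable by
Remark~\ref{integrals}, gives their cyclic order.

At a node at infinity we need the linear order of two separatrices. We argue in the same way, taking as third path
a vertical ray from $\partial\Omega$ to $\infty$ outside all the strips. Its initial point is put in $V$ from the
start.

Finally, let the limit be a cycle $\gamma\subset\R^2$. Let $B$ be the open disc of the sphere that contains $\gamma$
and is bounded by the leaf $\gamma_{\pm0.6\delta}$ on the side from which the $W_i$ arrive. It contains none of the
$a_i$. Join $q_2$ and $q_3$ to $b=q_1$ inside $B$. By Lemma~\ref{sep}, the resulting paths can be deformed as before
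to the true separatrices, cut at $\partial B$ and completed by disjoint arcs in $B$. So $\Theta$ again gives the
order. To compute it, we need the differences $f(q_1)-f(q_i)$, where $f$ is a holomorphic branch on $B$ of
$\log((w-a_j)/(w-a_k))$. Take a curve $c\in\mathcal C$ that separates $q_1$ from $a_1$. Since $c_1$ meets no annulus
other than $A_\gamma$, this curve lies in $A_\gamma\cap B$. Let $n\ne0$ be the difference of its winding numbers around
$q_1$ and $a_1$. Cauchy's formula gives
\[
f(q_1)-f(q_i)=\frac1{2\pi\sqrt{-1}\,n}\int_c f(w)\Big(\frac1{w-q_1}-\frac1{w-q_i}\Big)dw ,
\]
and the right hand side is computable by Remark~\ref{integrals}.

There are few triples, and stable separatrices are handled with $-X$. This completes the data of
Theorem~\ref{known}.(ii). \qed

\subsection{Proof of Theorem~\ref{main2}}

The set $\Delta$ lies in an algebraic hypersurface of degree $O(d^2)$, given by a product of two homogeneous
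resultants. By \cite{BCL}, the $t$-neighbourhood of such a hypersurface in the unit sphere has normalized measure at
most $t$ times a polynomial in its degree and in the dimension. Choose $L=k+O(\log d)$ so that
$\dist(X,\Delta)\ge2^{-L}$ outside a set of measure $2^{-k-1}$, and fix a field $X$ with this property.

We will cover $\{\alpha\in\R/2\pi\Z:X_\alpha\in\Sigma\}$ by a moderate number of intervals of total length at most
$2^{-L}$. Enlarging them by a small moderate $\delta$ at most doubles this bound. Since rotations preserve $\Delta$ and
the measure, the theorem then follows from Fubini's theorem. We use the notation of Subsection~\ref{ends}, with
$\kappa=2^{-L}/(Cd^2\Lambda_0)$ and $C$ large.

\emph{Step 1: the ends.} Suppose that $X_\alpha$ has a closed $\kappa$-curve that lies in an end or reaches height $U$.
We claim that closed $2\kappa$-curves of $X_\alpha$ cover a set $\{\varphi\in J,\ u\ge u_1\}$ in some end, with
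$|J|\ge1/(10\Lambda_0)$. In the first case take the upward translates of the curve. In the second case the curve climbs an
end and then descends. Lemma~\ref{climb}, applied in both directions of time, gives a point $p$ on the ascent and a point
$p'$ on the descent. It allows us to raise the arc from $p$ to $p'$ by any large amount, keeping the curve closed. This arc
first gains and then loses height at least $1$. Its projection $J$ cannot be shorter than $1/(10\Lambda_0)$, because then
its direction would be almost constant. This proves the claim.

By \eqref{disj}, these sets are disjoint for values of $\alpha$ more than $4\kappa$ apart modulo $\pi$. So such values are
covered by $O(d^2\Lambda_0)$ intervals of length $O(\kappa)$. Add the $\alpha$ that are within $10\kappa$, modulo $\pi$, of
one of the $O(d)$ critical values of $-\psi_\infty$. Divide the circle into equal intervals of length about $\kappa$, and let
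$B_1$ be the union of those that contain any of these values. Its length is at most $2^{-L-1}$.

For $\alpha\notin B_1$, all singular points are hyperbolic, and so is the equator if it is periodic. Indeed, a linear centre
or a non-hyperbolic periodic equator would give closed $\kappa$-curves in an end.

\emph{Step 2: cycles and near returns.} We work in the coordinate $w$, with a small moderate $\e$. Let $B_2$ be the set of
$\alpha$ for which the closed $5\e$-curves of $\xi_\alpha$ contained in $\Omega$ cover a set of area at least $\e^{3/4}$. By
\eqref{disj}, $B_2$ is covered by $\Lambda\e^{-3/4}$ intervals of length $\Lambda\e$, where $\Lambda$ does not depend on $\e$.
We take $\e$ so small that their total length is at most $2^{-L-1}$.

Let $\alpha\notin B_1\cup B_2$, and let $c$ be a closed $C^2$ $\e$-curve of $\xi_\alpha$, below height $U$, with curvature at
most $\Lambda$. Parametrize it by arclength and let $N$ be its left normal. For a small periodic function $n$, the signed angle
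from $\xi_\alpha$ to the tangent of $c+nN$ is
\begin{equation}\label{angle}
n'-an+\e_0+O\big(\Lambda(|n|+|n'|)^2\big),\qquad |\e_0|\le\e,
\end{equation}
where $a$ is the normal derivative of $\arg\xi_\alpha$ and $|a|\le\Lambda$. If $\oint a\ne0$, let $n$ be the periodic solution of
$n'=an+3\e$. It has constant sign. If $\oint a=0$, let $n$ be a positive periodic solution of $n'=an$ with maximum $1$.

Suppose that $\max|n|\ge\e^{2/3}$, and scale $n$ down so that equality holds. By \eqref{angle}, the curves $c+\nu nN$,
$|\nu|\le1$, are closed $5\e$-curves. Near the maximum, $|n|\ge\e^{2/3}/2$ on an arc of length $1/\Lambda$. So they cover an area
at least $\e^{2/3}/\Lambda\ge\e^{3/4}$, contrary to $\alpha\notin B_2$. Hence $\oint a\ne0$ and $\max|n|<\e^{2/3}$. By
\eqref{angle}, the curves $c\pm nN$ are then without contact. They bound an immersed compact annulus, free of zeros, that traps
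orbits in one direction of time.

We draw two consequences. First, every cycle of $X_\alpha$ lies below height $U$ by Step~1, and it is hyperbolic because $\oint a$
is the logarithm of its multiplier. Second, a saddle connection has no subarc of length at least $1$ whose ends have height at most
$1$ and are within $\e^2$ of each other. Such an arc could be closed up near its ends to a curve $c$ as above, which lies below
height $U$ by Step~1, and the connection would be trapped. By the pigeonhole principle, the part of a connection at height at most
$1$ has length at most $\Lambda\e^{-4}$.

\emph{Step 3: connections.} Fix one of the intervals of the division that is not in $B_1$. On it the separatrices continue with
$\alpha$. Fix an unstable one, issuing from a puncture $s$, and a stable one, tending to a puncture $s'$. We bound the number of
$\alpha\notin B_2$ for which they coincide. If $\alpha_1<\alpha_2$ are two such values, the second connection can cross the first one
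only from right to left. By \eqref{left}, it starts on the left of the first one and ends on its right. When $s=s'$ this contradicts
the Jordan curve theorem, so there is at most one value.

When $s\ne s'$, lift the connections to the universal cover of the sphere minus $\{s,s'\}$. Each lift separates the cover, so the same
contradiction shows that different connections make different numbers of turns. This number is measured by the variation of
$\arg((z-s)/(z-s'))$, where a factor is omitted if its puncture is $\infty$.

We claim that this variation has a moderate bound. This is true on the part at height at most $1$, by Step~2. Step~2 also bounds the
number of excursions into the ends that exceed height $1$. Each excursion is a simple arc in a half-cylinder with both ends on the
boundary, so $\varphi$ changes along it by less than $2\pi$, and it contributes $O(1)$. The two tails also contribute $O(1)$, because
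they are confined between the directions $\varphi(\alpha\pm5\kappa)$. This proves the claim.

So only a moderate number of $\alpha\notin B_1\cup B_2$ give a connection. For all the other $\alpha\notin B_1\cup B_2$ we have
$X_\alpha\notin\Sigma$. This is the required covering. \qed

\subsection{Relation with earlier work}\label{relation}

Guckenheimer \cite{Gu} used numerical orbits of rotated fields as curves without contact, in computer proofs of particular portraits.
Section~\ref{s2} develops this idea and that of \cite{GGT}. Pouly and Gra\c ca \cite{PG} integrate polynomial equations in time polynomial
in a length of the solution that grows with the elapsed time, and which in our setting can be exponential in $L$. The estimates of
Ilyashenko and Llibre \cite{IL} for quadratic systems, doubly exponential in the inverse distance to certain degenerate cases, show the
cost of controlling return maps through Gronwall's inequality. For fields given by circuits instead of polynomials, finding an approximate
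cycle is PSPACE-complete \cite{PV}.

Subdividing according to the size of high derivatives, as in Lemma~\ref{taylor}, goes back to Yomdin \cite{Y} and to Bombieri and Pila
\cite{BP}. Curves on which a high Lie derivative is small are known to approximate slow manifolds \cite{GKKZ}, and this is the role of our
rails. Fast iteration of maps close to the identity by means of truncated power series was used by Braverman \cite{Br} for parabolic Julia
sets.

\begin{remark}
The algorithm takes $\delta$ as input and does not verify that $X$ is $\delta$-stable. We have not tried to optimize the exponent, which is
large. The two families of \cite{GGT} have degenerate singular points at infinity, so they lie in $\Delta$, and Theorem~\ref{main1} does not
replace the explicit bounds obtained there.
\end{remark}

\subsection{A final application}\label{final}

In \cite{GGT} one homoclinic bifurcation value is enclosed in an interval of length about $10^{-9}$. On any segment between two generic
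systems with different portraits, the bifurcation set can be approached at a cost polynomial in the number of digits.

\begin{corollary}
Let $X^0,X^1\in\mathcal X_d$ be $2^{-L_0}$-stable fields with different phase portraits. For every $L\ge L_0$ one can find, in time polynomial
in $d+L$, a number $t\in[0,1]$ such that $(1-t)X^0+tX^1$ is within $2^{1-L}$ of the bifurcation set.
\end{corollary}

\begin{proof}
Run the algorithm with $\delta=2^{-L}$ at points of the segment, and return a failure symbol if it exceeds its time bound or gives no portrait.
Portraits are trees of labelled planar maps, so they can be compared up to isomorphism in polynomial time. The answers at the two ends differ.
After $L+1$ bisections we have two fields, at distance at most $\delta$, with different answers. If both were farther than $\delta$ from $\Sigma$,
both answers would be correct by Theorem~\ref{main1}, and they would be equal by Theorem~\ref{known}.(i). So one of the two fields is within
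$\delta$ of $\Sigma$, and both are within $2\delta$.
\end{proof}

\end{document}
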